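\documentclass{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bk}{\Bbbk}
\newcommand{\Sim}{\mathbb{L}}
\newcommand{\Til}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bw}{\mathbf{k}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\add}{add}

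\title{The simple character formula fails above the Coxeter number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Riche and Williamson expressed the characters of the projective $G_1T$-modules, and hence those of the simple $G$-modules, through the $p$-canonical basis of the periodic module, for $p\ge 2h-1$. They left open whether $p>h$ is enough. We show that it is not, and that no bound of the form $h+\mathrm{const}$ is enough either. For $G=\mathrm{SL}_n$ their formula, and with it Donkin's tilting module conjecture, fails for every prime with $h<p\le h+c\,h^{1/5}(\log h)^{-3/5}$, where $c>0$ is an absolute constant.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The character formula}

Let $G$ be a simply connected semisimple group over an algebraically closed field $\bk$ of characteristic $p$, with maximal torus $T$, first Frobenius kernel $G_1$ and Coxeter number $h$. Assume that $p>h$. Each alcove $A$ labels a baby Verma module $\widehat Z_A$ and an indecomposable projective $G_1T$-module $\widehat Q_A$. The elements
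\[
q_A=\sum_B(\widehat Q_A:\widehat Z_B)\,B
\]
determine the characters of all simple $G$-modules. Riche and Williamson constructed a $p$-canonical basis $({}^p\underline{P}_A)$ in Lusztig's periodic module, and proved in \cite[Theorem~1.2]{rw} that
\begin{equation}\label{eq:rw}
q_A=({}^p\underline{P}_{\hat A})_{v\mapsto1}\qquad\text{for every alcove $A$,}
\end{equation}
provided that $p\ge 2h-1$. Both sides of \eqref{eq:rw} make sense for all $p>h$. This paper is about the primes between $h$ and $2h$.

\subsection{Donkin's conjecture}

We write $\Sim(\lambda)$, $\Delta(\lambda)$, $\nabla(\lambda)$ and $\Til(\lambda)$ for the simple, Weyl, induced and indecomposable tilting modules of highest weight $\lambda$. Donkin \cite{donkin} conjectured the following.
\begin{itemize}
\item[(D)] For every restricted weight $\lambda$, the module $\Til(2(p-1)\rho+w_0\lambda)$ restricts to the injective hull of $\Sim(\lambda)$ over $G_1T$.
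\end{itemize}
The bound in \cite{rw} comes from Jantzen's theorem that (D) holds for $p\ge 2h-2$. Bendel, Nakano, Pillen and Sobaje \cite{bnps3} have since proved (D) for $p\ge 2h-4$, which extends \eqref{eq:rw} accordingly, see \cite[Remark~2.9]{ar}. The same authors found counterexamples to (D) in \cite{bnps0,bnps2}, all with $p<h$ and none in type $\mathbf A$. Whether $p>h$ suffices is left open in \cite[Remark~1.6]{rw}. It is conjectured in \cite[\S4]{bnps4} that (D) holds for all $p\ge h$, and for all $p$ in type $\mathbf A$.

\subsection{Statement}

\begin{thm}\label{thm:main}
There is an absolute constant $c>0$ with the following property. If $G=\mathrm{SL}_n$, so that $h=n$, and if
\[
h<p\le h+c\,\frac{h^{1/5}}{(\log h)^{3/5}},
\]
then \textup{(D)} fails for $G$, and \eqref{eq:rw} fails for at least one alcove.
\end{thm}

\begin{cor}
For every sufficiently large prime $p$ and every integer $k$ with $1\le k\le p^{1/6}$, both \textup{(D)} and \eqref{eq:rw} fail for $\mathrm{SL}_{p-k}$. In particular, no hypothesis of the form $p\ge h+\mathrm{const}$ implies either statement.
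\end{cor}

\begin{rmk}
\begin{enumerate}
\item We do not determine the exact range of validity of \eqref{eq:rw}. In particular, we have not been able to decide whether the coefficient $2$ in the bound $2h-4$ is optimal. The proof also does not name an alcove at which \eqref{eq:rw} fails.
\item For the primes in Theorem~\ref{thm:main}, simple characters can still be recovered from $p$-Kazhdan--Lusztig polynomials, by \cite{sobaje,rw-smith}. That method uses tilting modules of much larger highest weight.
\end{enumerate}
\end{rmk}

\subsection{Outline of the proof of Theorem~\ref{thm:main}}

We work with $\mathrm{GL}_n$. Let $\cT$ be the class of modules $N$ such that $\Hom_{G_1}(N,X)$ is the Frobenius twist of a tilting module for every tilting module $X$ which is injective over $G_1$. Under (D), restricted simple modules lie in $\cT$, and $\cT$ is stable under translation functors and direct summands. The idea of testing (D) on $G$-modules of this kind goes back to \cite{bnps0,bnps2}.

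In Section~\ref{sec:klr} we show that translates of simple modules can have prescribed direct summands. This is a statement about quiver Hecke algebras. As in Williamson's torsion explosion \cite{williamson}, we use Euler classes on towers of Grassmann bundles to produce the number $p$ in about $\log p$ steps. Here the computation is done with vector bundles of large rank, which lets us control a whole module and not only an intersection number. In Section~\ref{sec:donkin} we deduce that (D) forces certain explicit quotients of tilting modules to lie in $\cT$. In Section~\ref{sec:example} we find such a quotient which is not in $\cT$. Its definition involves about $p-n$ operators, and the construction of Section~\ref{sec:klr} fits into $\mathrm{GL}_n$ once $n$ exceeds a constant times $(p-n)^5(\log p)^3$.

\section{Translation functors}\label{sec:prelim}

From now on $G=\mathrm{GL}_n$ with $p>n\ge3$, unless stated otherwise. We denote by $V$ the natural module and by $\epsilon_1,\dots,\epsilon_n$ its weights. All modules are finite-dimensional.

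\subsection{The abacus}\label{ss:abacus}

We record a dominant weight $\lambda$ by placing \emph{beads} at the integers $\lambda_i-i+1$. The integer $tp+j$ with $1\le j\le p$ is written $(t,j)$. It lies at \emph{level} $t$ on \emph{runner} $j$.

The tensor $\Omega=\sum e_{ik}\otimes e_{ki}$ acts on $M\otimes V$. For $1\le j\le p-1$ let $F_jM$ be its generalized eigenspace for the eigenvalue $j$. Let $E_j$ be the biadjoint functor, a summand of $-\otimes V^*$. The module $F_j\nabla(\lambda)$ has a good filtration with one factor for each way of moving a bead from a position $(t,j)$ to a vacant position $(t,j+1)$. The functor $E_j$ does the reverse, and the divided powers $F_j^{(k)}$, $E_j^{(k)}$ move $k$ beads at once.

These functors form a categorical action of $\mathfrak{sl}_p$ in which the \emph{dot} on $F_j$ is $\Omega-j$, see \cite[\S7.5]{cr} and \cite{bk,rouquier}. In particular $E_iF_j\cong F_jE_i$ for $i\ne j$. If runner $j$ carries $k\ge0$ more beads than runner $j+1$, then
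\begin{equation}\label{eq:sl2}
E_jF_j\cong F_jE_j\oplus \mathrm{id}^{\oplus k},
\end{equation}
and the symmetric relation holds if it carries fewer.

Let $\cO$ be the ring of Witt vectors of $\bk$. Tilting modules, induced modules and the functors above lift to $\cO$. On such a lift, the dot on $F_j$ or $E_j$ has eigenvalue $tp$ on a factor obtained by moving a bead at level $t$.

\subsection{Central operators}\label{ss:central}

The Capelli determinant is a polynomial in a variable $u$ whose coefficients are $G$-invariant elements of the enveloping algebra of $\mathfrak{gl}_n(\mathbb Z)$. It acts on a highest weight vector by $\prod_b(u-b)$, where $b$ runs over the beads. On a module lying in one block, Hensel's lemma factors it uniquely into monic polynomials $\pi_1(u),\dots,\pi_p(u)$, with $\pi_j$ congruent to a power of $u-j$ modulo nilpotents. Let $z_j$ be the sum of the roots of $\pi_j(u+j)$.

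This defines a nilpotent natural endomorphism $z_j$ of every $G$-module, which kills highest weight vectors. It lifts to $\cO$. Its eigenvalue on the lift of $\nabla(\lambda)$ is $p$ times the sum of the levels of the beads on runner $j$.

Every module is a subquotient of a tilting module. Hence a linear relation between dots and the operators $z_j$ can be checked on lifts of tilting modules, that is, on eigenvalues. For instance, $E_j$ and $F_j$ commute with $z_j+z_{j+1}$, and with $z_i$ for $i\ne j,j+1$. Since $E_j$, $F_j$ and $z_j$ are defined through the Lie algebra, they commute with tensoring by a Frobenius twist $U^{(1)}$.

\subsection{Truncation}

Let $G'=\mathrm{GL}_{n-1}$ act on the last $n-1$ coordinates. When we pass from $G$ to $G'$ we delete the first bead and let the others keep their positions. Suppose that all weights of $M$ have first coordinate at most $b$. We denote by $\tr_bM$ the sum of the weight spaces with first coordinate $b$. The functor $\tr_b$ is exact, preserves tilting modules, and commutes with $E_j$ and $z_j$. It sends $\Sim(\lambda)$ and $\nabla(\lambda)$ to the corresponding $G'$-modules if the first bead of $\lambda$ is at $b$, and to zero otherwise, see \cite[II.2.11, II.5.21]{jantzen} and \cite{donkin}.

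\subsection{The sum formula}

Let $J(\lambda)$ be the sum of the characters of the proper terms of the Jantzen filtration of $\Delta(\lambda)$. By \cite[II.8.19]{jantzen},
\begin{equation}\label{eq:sum}
J(\lambda)=\sum_{b>b'}\ \sum_{0<kp<b-b'}v_p(kp)\,\chi(\lambda_{b,b',k}).
\end{equation}
Here $b$ and $b'$ are beads, $\chi$ is the Weyl character, and $\lambda_{b,b',k}$ is obtained by replacing $b$ with $b'+kp$ and $b'$ with $b-kp$. A term vanishes unless both new positions are vacant.

\begin{lem}\label{lem:coker}
Let $M$ be a tilting module with $\ch M=\chi(\nu)+J(\nu)$. Assume that on the lift of $M$, the eigenvalues of $z_j$ on the other factors differ from its eigenvalue on $\nabla(\nu)$ by elements of valuation $1$. Then $M/z_jM\cong\nabla(\nu)$.
\end{lem}

\begin{proof}
We work over $\cO$. We have $\Delta=\Delta(\nu)\subset M$ and a surjection $M\to\nabla(\nu)$, with kernel $\Gamma$. The module $M/(\Delta\oplus\Gamma)$ is the cokernel of $\Delta\to\nabla(\nu)$. Its length is the dimension of $J(\nu)$, which is $\rk\Gamma$.

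Let $z$ be $z_j$ minus its eigenvalue on $\nabla(\nu)$. Then $z\Delta=0$ and $zM\subset\Gamma$, and the determinant of $z$ on $M/\Delta$ has valuation $\rk\Gamma$. So $zM$ and $\Gamma$ have the same colength in $M/\Delta$, and they are equal.
\end{proof}

\begin{rmk}\label{rmk:rank1}
The lemma applies to the tilting module $\Til(p)$ of a Levi subgroup of semisimple rank one, with simple root $\alpha$, if $j$ is the runner of either of the two beads involved. In that case it says that $f_\alpha v$ is a nonzero vector in the image of $z_j$, where $v$ is a highest weight vector.
\end{rmk}

\section{Simple modules with a prescribed summand}\label{sec:klr}

\subsection{Statement}

Let $R$ be the quiver Hecke algebra over $\bk$ of type $\mathbf A_{p-1}$, with letters $1,\dots,p-1$. We normalize it so that the double crossing of two adjacent letters is, up to sign, the difference of their dots. Dots act nilpotently on all modules considered. For a module $D$ and a word $\bi$ we write $D_\bi$ for the word space, and we call $\bi$ a word of $D$ if $D_\bi\neq0$. We set $\Res_\bj D=\bigoplus_\bi D_{\bi\bj}$. This is an $R$-module on which the dots of $\bj$ act. Let $\varepsilon_j^*(D)$ be the largest $k$ such that some word of $D$ begins with $j^k$. Put $l=\lceil\log_2p\rceil$.

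\begin{thm}\label{thm:klr}
There is an absolute constant $c_0\ge1$ with the following property. Let $m\ge2$ satisfy $c_0l^3m^5\le p$, and let $S\subset\{1,\dots,m\}$ have at least two elements. Then there are integers $e_j\ge0$, for $j>m$, with $\sum_j je_j\le c_0l^3m^5$, for which the following holds.

Let $D''$ be a simple module in the letters $1,\dots,m$, whose words contain the letter $m$ exactly $m$ times. Let $\bj$ be a word which also contains it $m$ times, and let $x_1,\dots,x_m$ be the dots on these occurrences, from left to right. Then there are a simple module $D$ and a word $\bw$ such that:
\begin{enumerate}
\item $\sum_{s\in S}x_s\Res_\bj D''$ is a direct summand of $\Res_\bw D$;
\item $\varepsilon^*_j(D)\le\varepsilon^*_j(D'')$ for $j\le m$, and $\varepsilon^*_j(D)\le e_j$ for $j>m$.
\end{enumerate}
\end{thm}

In this section, varieties are complex and cohomology has coefficients in $\bk$. We let $C$ be the coinvariant algebra of the symmetric group in the variables $\xi_1,\dots,\xi_m$, and $I\subset C$ the ideal generated by the $\xi_s$ with $s\in S$.

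\subsection{Gluing two simple modules}

The following lemma is a variant of a standard argument on heads of convolution products.

\begin{lem}\label{lem:glue}
Let $D'$ and $D''$ be simple. Assume that every word of $D'$ ends with a letter which does not occur in $D''$. Then $D'\circ D''$ has a simple head $D$, and $\varepsilon_j^*(D)\le\varepsilon_j^*(D')+\varepsilon_j^*(D'')$.

Let $\bi$ be a word which is a shuffle of words $\bi'$ of $D'$ and $\bi''$ of $D''$ in exactly one way. Assume that no letter of $\bi''$ precedes an equal letter of $\bi'$. Then, compatibly with the dots,
\[
D_\bi\cong e\cdot(D'_{\bi'}\otimes D''_{\bi''}),\qquad e=\prod(x''-x').
\]
The product runs over the pairs in which a letter $j$ of $\bi''$, with dot $x''$, precedes a letter $j\pm1$ of $\bi'$, with dot $x'$.
\end{lem}

\begin{proof}
Let $\iota$ be the idempotent of the parabolic subalgebra from which we induce. No nonempty suffix of a word of $D'$ has the same letters as a prefix of a word of $D''$. Hence $\iota(D'\circ D'')=D'\boxtimes D''$. This subspace is simple and generates, so $\{u:\iota Ru=0\}$ is the unique maximal submodule. The inequality holds because the words of $D$ are shuffles.

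The $\bi$-word space of $D'\circ D''$ is $\psi_w(D'_{\bi'}\otimes D''_{\bi''})$, where $\psi_w$ is the diagram of the shuffle. By uniqueness of the shuffle, $\psi_wu$ lies in the maximal submodule if and only if $\psi_{w^{-1}}\psi_wu=0$. No equal letters cross, so $\psi_{w^{-1}}\psi_w=\pm e$.
\end{proof}

\subsection{Programs}

Let $W=\mathbb C^g$. A \emph{program} is a list of instructions which act on a partial flag $0=W_0\subset W_1\subset\dots\subset W$, initially trivial. The instructions are:
\begin{itemize}
\item \emph{insert} a subspace of given dimension between two consecutive members;
\item \emph{enlarge} a member to a subspace of given dimension inside the next one;
\item \emph{forget} a member, that is, enlarge it to the next one;
\item \emph{mark} the smallest member $W_1$, which leaves the flag unchanged.
\end{itemize}
The runs of a program form a tower $Z$ of Grassmann bundles. Each mark defines a globally generated bundle $W_1^*$ on $Z$. A linear form on $W$ gives a section, which vanishes where $W_1$ lies in the kernel of the form. Let $\gamma\in H^*(Z)$ be the product of the Euler classes of all these bundles.

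All our programs start in the same way. We insert a subspace $X_0$ of codimension $m$, mark it $m$ times, and insert $X_1\subset\dots\subset X_m=W$ in this order, with one-dimensional quotients. We set $\xi_s=c_1(X_s/X_{s-1})$.

\begin{lem}\label{lem:program}
Consider a program with $N_1$ insertions and $N_2$ marks, where $m+N_1+N_2<p$. There is a simple module $D'$ in letters $>m$ with
\[
\textstyle\sum_j j\,\varepsilon_j^*(D')\le(g+N_2)(m+N_1+1),
\]
and a word $\bi$ such that $D'_\bi$ is a direct sum of one or more copies of $\gamma H^*(Z)$. The dots on the last $m$ occurrences of the letter $m+1$ act as $\xi_1,\dots,\xi_m$.
\end{lem}

\begin{proof}
Consider chains $W=W^{(m)}\supset W^{(m+1)}\supset\dots\supset W^{(m+N_1)}$ in which all terms but the first are initially zero. Read a letter $j$ as the instruction to enlarge $W^{(j)}$ by one dimension inside $W^{(j-1)}$. A word $\bi$ in which each of $m+1,\dots,m+N_1$ occurs $g$ times then defines a tower $Z_\bi$ of projective bundles, possibly empty. The space $\bigoplus_\bi H^*(Z_\bi)$ is a simple $R$-module, on which the dots act by the first Chern classes of the added lines, up to a common sign which plays no role. Indeed, it corresponds to the simple object of lowest weight in the categorical action on the cohomology of partial flag varieties of $W$, see \cite[\S6]{kl} and \cite{rouquier}. It has $\varepsilon^*_{m+1}=g$, and its other $\varepsilon_j^*$ vanish.

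We encode the program as such a word. The members of the flag will be the nonzero $W^{(j)}$, with repetitions allowed. To enlarge a member, we enlarge its copies in turn. To insert a member, we first shift all smaller members one place along the chain, starting with the smallest. This uses one new letter. At the end we enlarge everything to $W$. For the resulting word, $Z_\bi$ is an iterated flag bundle over $Z$, so $H^*(Z_\bi)$ is free over $H^*(Z)$.

A mark corresponds to a prefix of the word. If $s-1$ is the largest letter in this prefix, then $W_1=W^{(s-1)}$. Its Euler class is, up to sign, the product of the dots on the letters $s-1$ of the prefix. Let $t$ be the smallest letter exceeding all those used so far, and insert $(s,s+1,\dots,t)$ after the prefix. Apply Lemma~\ref{lem:glue}, taking as first factor the one-dimensional module with this word. The shuffle is unique, because $t$ occurs once and the prefix has no letter $\ge s$. So the word space is replaced by its image under the Euler class, and only $\varepsilon^*_s$ can increase, by at most one. We treat all marks in this way, from the last to the first.
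\end{proof}

\subsection{Computing with Chern classes}\label{ss:chern}

We now impose, for some of the marks, that $W_1$ lies in a general hyperplane. By Bertini's theorem these conditions are transverse. Suppose that the conditions imposed so far make the current flag a flag of subbundles over a projective variety $B$ of dimension at most $d$.

Let $k\ge d$, and assume that $\rk(W_i/W_{i-1})\ge k+d$. Enlarge $W_{i-1},\dots,W_1$ in turn by $k$ dimensions, insert a new smallest member $A$ of dimension $k$, and mark it $\rk W_i-k$ times. Let $H$ be the intersection of the corresponding hyperplanes. The conditions $W_i+H\ne W$ and $W_{i-1}\cap H\ne0$ both have codimension greater than $d$, so for general $H$ they hold nowhere on $B$. Hence over each point of $B$ there is exactly one solution:
\[
A=W_i\cap H,\qquad W_j\ \text{is replaced by}\ W_j\oplus A\quad(0<j<i).
\]
The total Chern classes satisfy $c(A)=c(W_i)$. This gives three operations.
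\begin{itemize}
\item \emph{Copy}: take $i=1$. This creates a new smallest member with the same Chern class as the old one.
\item \emph{Add $W_i$}: take $k=d$ and forget $A$. This requires $\rk(W_i/W_{i-1})\ge2d$ and lowers that rank by $d$. It multiplies $c(W_1)$ by $c(W_i)$ and preserves $W_j/W_{j-1}$ for $1<j<i$.
\item \emph{Square}: copy with $k=\rk W_1-2d$, add the old $W_1$, and forget it. This requires $\rk W_1\ge3d$. It squares $c(W_1)$ and lowers $\rk W_1$ by $d$.
\end{itemize}

Write $S=\{s_1<\dots<s_q\}$. Let $\mathcal S$ be the tautological bundle on the Grassmannian $\mathrm{Gr}(q-1,2m)$. Let $B'$ be the bundle of full flags in $\mathbb C\oplus\mathcal S$, with Chern roots $\eta_1,\dots,\eta_q$. Let $B$ be the product of $B'$ and the flag variety of $\mathbb C^m$. Then $H^*(B)=C\otimes H^*(B')$ and $\dim B\le d:=2m^2$. Put
\[
\delta=\prod_{i=1}^q(\eta_i-\xi_{s_i}).
\]

\begin{lem}\label{lem:delta}
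Assume that $p>d$. There is a program with $g=O(lm^3)$, $N_1=O(lm)$ and $N_2=O(l^2m^4)$ for which $\gamma H^*(Z)\cong\delta H^*(B)$, compatibly with $\xi_1,\dots,\xi_m$. The implied constants are absolute.
\end{lem}

\begin{proof}
After the common start, insert successively smallest members $U_2\supset U_1\supset Y_0$ with
\[
\dim X_0/U_2=(2lm+1)d,\qquad \dim U_2/U_1=2m,\qquad\dim U_1/Y_0=1,
\]
and $\dim Y_0=(4l+4)d$. This determines $g$. Mark each of them as often as its codimension in the previous one. The hyperplane conditions then make $X_0$, $U_2$, $U_1$ and $Y_0$ constant. Insert $Y_q$ between $U_1$ and $U_2$ with $\dim Y_q/Y_0=q$, forget $U_1$ and $U_2$, and insert a full flag $Y_1\subset\dots\subset Y_{q-1}$ between $Y_0$ and $Y_q$. The solutions so far form the variety $B$, and $\eta_i=c_1(Y_i/Y_{i-1})$.

For $i=1,\dots,q$ we now proceed as follows. At this point $Y_{i-1}$ is the smallest member. Forget the $X_s$ with $s<s_i-1$, and make a copy of rank $(4l+2)d$. Then treat the four members
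\[
Y_{i-1},\quad Y_i,\quad X_{s_i-1},\quad X_{s_i}
\]
in turn, forgetting the first and the third as soon as they have been treated. To treat a member, square $l$ times, and after each squaring either add that member or do nothing.

The rank conditions are met. There are $4l$ squarings for each $i$, so the smallest member has rank at least $3d$ before each of them. Its corank in the next member never drops below $2d$. In the whole program, members $X_s$ are added at most $2lm$ times.

Treating a member $K$ replaces $c(W_1)$ by $c(W_1)^{2^l}c(K)^k$, with any prescribed $0\le k<2^l$. Since $p>d$, the $p$-th power of any total Chern class is $1$ in $H^*(B)$. Since $p$ is odd and $2^l\ge p$, we can therefore prescribe all four exponents modulo $p$. We arrange that the smallest member $A_i$ ends up with
\[
c(A_i)=\frac{c(Y_{i-1})\,c(X_{s_i})}{c(Y_i)\,c(X_{s_i-1})}=\frac{1+\xi_{s_i}}{1+\eta_i}.
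\]
Finally insert a line in $A_i$, mark it $\rk A_i$ times, and forget the line and $A_i$. The quotients $Y_j/Y_{j-1}$ for $j>i$ have not changed, so we can pass to $i+1$. There are $O(lm)$ operations in all, each with one insertion and at most $g$ marks. This gives the stated bounds.

Impose the hyperplane conditions for all marks except those on the lines. The zero locus $\Gamma\subset Z$ is the fibre product over $B$ of the bundles $\mathbb P(A_i)$. Let $\zeta_i$ be the hyperplane class of $\mathbb P(A_i)$. Then $\gamma=[\Gamma]\prod\zeta_i^{\rk A_i}$. The push-forward of $\zeta_i^{\rk A_i+k}$ to $B$ is the term of degree $k+1$ in $c(A_i)^{-1}$, namely $(\eta_i-\xi_{s_i})(-\xi_{s_i})^k$. Hence, for $f\in H^*(B)[\zeta_1,\dots,\zeta_q]$,
\[
\int_\Gamma f\prod_i\zeta_i^{\rk A_i}=\int_B\delta\, f(-\xi_{s_1},\dots,-\xi_{s_q}).
\]
By Poincar\'e duality, $\gamma H^*(Z)$ is the quotient of $H^*(Z)$ by the radical of the form $\int\gamma ff'$, and similarly for $\delta H^*(B)$. The map $H^*(Z)\to H^*(\Gamma)$ is onto, since $H^*(\Gamma)$ is generated by Chern classes of tautological bundles. The displayed identity therefore identifies the two quotients.
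\end{proof}

\begin{lem}\label{lem:ideal}
The ideal $I$ is a direct summand of the $C$-module $\delta H^*(B)$.
\end{lem}

\begin{proof}
We have $\eta_1\cdots\eta_q=0$, because $\mathbb C\oplus\mathcal S$ has a trivial summand. So integration over $B'$ maps $\delta H^*(B)$ into $I$. Let $u\in H^*(B')$ be the class of a point. It suffices to show that $\xi_{s_i}u\in\delta H^*(B)$ for all $i$, since $f\mapsto fu$ is then a section.

The ring $H^*(B')$ is symmetric in the $\eta_j$. Its quotient by $\eta_i$ is the cohomology of the variety of flags of subspaces of dimensions $1,\dots,q-1$ in $\mathbb C^{2m}$. There the monomial $f_i=\prod_{j\ne i}\eta_j^m$ is nonzero. By Poincar\'e duality there is $u_i\in H^*(B')$ with $\eta_iu_i=0$ and $f_iu_i=u$. As $\xi_s^m=0$ in $C$, the element $\eta_j-\xi_{s_j}$ divides $\eta_j^m$. Thus $\delta$ divides $(\eta_i-\xi_{s_i})f_iu_i=-\xi_{s_i}u$.
\end{proof}

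\subsection{Proof of Theorem~\ref{thm:klr}}

Apply Lemma~\ref{lem:program} to the program of Lemma~\ref{lem:delta}, and set $e_j=\varepsilon_j^*(D')$. Then $\sum je_j=O(l^3m^5)$. For $c_0$ large enough, the hypotheses on $p$ in these two lemmas hold. By Lemma~\ref{lem:ideal}, the $C$-module $D'_\bi$ has $I$ as a summand.

Let $D$ be the head of $D'\circ D''$. Then (2) follows from Lemma~\ref{lem:glue}. Shuffle $\bi$ and $\bj$ into a word $\bw$ in which the distinguished dots appear in the order $\xi_1,x_1,\xi_2,x_2,\dots,\xi_m,x_m$. Put $K=\Res_\bj D''$. By Lemma~\ref{lem:glue},
\[
\Res_\bw D\cong e\cdot(D'_\bi\otimes K),\qquad e=\prod_{s<s'}(x_s-\xi_{s'}).
\]
This is an isomorphism of $R$-modules, because the letters of $K$ are smaller than $m$ and so commute with those of $D'$.

Symmetric polynomials in $x_1,\dots,x_m$ are central. Those without constant term therefore vanish on $D''$, and $K$ is a $C$-module. In $C\otimes C$, the element $e$ is the class of the diagonal of the flag variety, up to sign \cite{fulton}. Hence $e\,(x_s-\xi_s)=0$ for all $s$. Moreover the map $y\mapsto e\,(1\otimes y)$ from $K$ to $C\otimes K$ is injective, since its component in the top degree of $C$ is $\pm\mathrm{id}$. So the summand $e\,(I\otimes K)$ of $\Res_\bw D$ is isomorphic to $IK=\sum_{s\in S}x_sK$. \qed

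\section{A consequence of Donkin's conjecture}\label{sec:donkin}

In this section we assume that (D) holds for $\mathrm{SL}_n$, or equivalently for $G=\mathrm{GL}_n$.

\subsection{The class $\cT$}

For restricted $\lambda$, let $Q(\lambda)$ be the tilting module in (D). By \cite[E.8, E.9]{jantzen}, every tilting module $X$ which is injective over $G_1$ is a direct sum of modules $Q(\lambda)\otimes\Til(\mu)^{(1)}$. For such an $X$ we consider the exact contravariant functor
\[
H_X(M)=\Hom_{G_1}(M,X)^{(-1)}.
\]
Let $\cT$ be the class of modules $M$ such that $H_X(M)$ is tilting for all such $X$. It contains every tilting module $M$, as one sees by decomposing $M^*\otimes X$ and taking $G_1$-invariants. It is stable under summands and under tensoring with $V$ and $V^*$, hence under $E_j$ and $F_j$.

We call an injection $N\to M$ \emph{pure} if $H_X(M)\to H_X(N)$ splits for all $X$. Purity is preserved by the $E_j$. If a composite $N\to M\to M'$ is pure, then so is $N\to M$. The inclusion $\Sim(\lambda)\to Q(\lambda)$ is pure. Indeed, the only indecomposable $X$ with $H_X(\Sim(\lambda))\ne0$ are the modules $Q(\lambda)\otimes\Til(\mu)^{(1)}$, and for these the identity of $Q(\lambda)$ gives a splitting.

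\subsection{The Schur functor}\label{ss:schur}

Let $L_0=\Sim(\lambda_0)$ be a restricted simple tilting module which is killed by all $E_j$. Let $\Lambda_j$ be the number of its beads on runner $j$ minus the number on runner $j+1$. For a word $\bi=(i_1,\dots,i_k)$ put $F_\bi=F_{i_k}\cdots F_{i_1}$, and let $E_\bi$ be the adjoint functor. Let $\bP=\bigoplus_\bi F_\bi L_0$, a tilting module. The category $\add\bP$ of summands of sums of copies of $\bP$ is stable under $E_j$ and $F_j$.

By the uniqueness of minimal categorifications \cite[Theorem~4.25]{rouquier}, see also \cite{kk}, the algebra $\End_G(\bP)$ is the cyclotomic quotient $R^\Lambda$ of $R$. We view $\cH=\Hom_G(\bP,-)$ as a functor to $R^\Lambda$-modules. Then $\cH E_\bj\cong\Res_\bj\cH$, compatibly with the dots. A simple $R$-module $D$ is an $R^\Lambda$-module if and only if $\varepsilon_j^*(D)\le\Lambda_j$ for all $j$, see \cite[\S2]{lv}.

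Let $\mathcal C$ be the Serre subcategory generated by the composition factors of $\bP$. The centre of $G$ separates $L_0$ from the other simple objects of $\mathcal C$, and $L_0$ has no self-extensions. So $L_0$ is projective and injective in $\mathcal C$, and by adjunction so is $\bP$. Thus $\cH$ is a quotient functor on $\mathcal C$.

The module $\bP$ has the same simple modules in its head and socle, being tilting. So a module which is both a submodule and a quotient of objects of $\add\bP$ has no nonzero submodule or quotient killed by $\cH$. On such modules $\cH$ is fully faithful.

\begin{prop}\label{prop:pure}
Let $M\in\add\bP$, and let $N\subset M$ be a quotient of an object of $\add\bP$. Assume that $\cH(N)$ is a summand of $\Res_\bw D$ for a simple $R^\Lambda$-module $D$. Then $M/N\in\cT$.
\end{prop}

\begin{proof}
Let $L\in\mathcal C$ be the simple module with $\cH(L)=D$. It embeds in some $F_\bi L_0$, and hence in $X=F_\bi Q(\lambda_0)$. The module $E_\bi L$ is a sum of copies of $L_0$. Therefore $G$ acts trivially on
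\[
\Hom_{G_1}(L,X)\cong\Hom_{G_1}(E_\bi L,Q(\lambda_0)).
\]
By Steinberg's tensor product theorem, $L=\Sim(\lambda)$ with $\lambda$ restricted. It also follows that every summand $Q(\lambda)\otimes\Til(\mu)^{(1)}$ of $X$ has $\mu=0$. So the inclusion $L\to Q(\lambda)$ factors through $F_\bi L_0$, and $L\to F_\bi L_0$ is pure.

By full faithfulness, $N$ is a summand of $E_\bw L$. We obtain a pure injection $N\to E_\bw F_\bi L_0$. Its target is injective in $\mathcal C$, so it extends to $M$. Hence $N\to M$ is pure, and each $H_X(M/N)$ is a summand of the tilting module $H_X(M)$.
\end{proof}

\section{The counterexample}\label{sec:example}

We set
\[
a=p-n+3,\qquad m=a+3,
\]
and we assume that
\begin{equation}\label{eq:size}
n\ge(c_0+1)\,l^3m^5.
\end{equation}
Let $e_j$ be the integers given by Theorem~\ref{thm:klr} for $S=\{2,4,5,\dots,m\}$.

\subsection{The weights}\label{ss:weights}

By \eqref{eq:size} we can choose integers $m<k_1\le\dots\le k_r$ with sum $n-2m+2$, at least $e_j$ of which are equal to $j$, for each $j$. We place beads at $(t,1),\dots,(t,k_t)$ for $1\le t\le r$, and call these the \emph{middle beads}. We specify a weight by listing its other beads, the \emph{outer beads}. These will lie on runners $\le m+1$ and at levels between $1-a$ and $r+3$. Note that fewer than $p$ levels are involved, and that $E_j$ and $F_j$ cannot move a middle bead if $j\le m$.

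Suppose that the beads on each runner occupy consecutive levels, and consider a nonzero term of \eqref{eq:sum}. The vacant position $b'+kp$ lies above the beads of its runner, hence at a level $>r$. So $b$ is an outer bead, and its runner is occupied at all levels $1,\dots,r$. Thus $b-kp$ and $b'$ lie at levels $\le0$. In summary:
\begin{equation}\label{eq:terms}
\text{$b'$ has level $\le0$, and $b$ exceeds a vacant position above $b'$ on its runner.}
\end{equation}
If there is no such pair we call the weight a \emph{core}. Its Weyl module is then simple and tilting. The same applies to $G'$.

In the next table, the \emph{single beads} are one bead at each of the $a+2$ levels $1-a,\dots,0,r+2,r+3$. We define three simple tilting modules, whose highest weights are cores.
\[
\begin{array}{c|c|c}
&\text{runner of the single beads}&\text{runners occupied at level }r+1\\\hline
L_0&1&1,\dots,m-1\\
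L_1&m+1&3,\dots,m+1\\
L_2&m-2&2,\dots,m
\end{array}
\]
The module $L_0$ is as in \S\ref{ss:schur}, with $\Lambda_j\ge e_j$ for $j>m$. For a suitable word $\bi$ in the letters $\le m$, the module $F_\bi L_0$ is a nonzero sum of copies of $L_1$. This word contains the letter $m$ exactly $a+3=m$ times.

\subsection{The module $N$}

Apply the following functors to $L_1$, in the order listed.
\begin{enumerate}
\item For $j=3,\dots,m-1$ in turn, apply $E_m,E_{m-1},\dots,E_j$. This moves one single bead from runner $m+1$ to runner $j$.
\item Apply $E_2^{(2)},\dots,E_{m-2}^{(2)},E_{m-1}$. This shifts the outer beads on runners $3,\dots,m$ one step to the left.
\item Apply $E_m,E_{m-1},E_m$.
\end{enumerate}
Let $M$ be the resulting tilting module. Its good filtration is multiplicity free. In each factor, level $r+1$ is occupied on runners $2,\dots,m-1$ and on one of the runners $m$, $m+1$. The single beads lie, in any order, on runners $2,\dots,m-1$ and on the other one of $m$, $m+1$. We set
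\[
N=M/(z_2M+\dots+z_{m-2}M+z_mM).
\]

\begin{prop}\label{prop:inT}
If \textup{(D)} holds, then $N\in\cT$.
\end{prop}

\begin{proof}
Let $\Xi=E_mE_{m-1}E_{m-2}^2\cdots E_1^2$, which shifts all outer beads one step to the left. Let $E_\bj$ be the composite of the functors in (1)--(3) and $\Xi$, with ordinary powers in place of divided powers. Then $E_\bj L_1$ is a sum of copies of $\Xi M$.

The word $\bj$ contains the letter $m$ exactly $m$ times. The dot $x_1$ belongs to $\Xi$, the dots $x_2,x_3$ belong to (3), and $x_4,\dots,x_m$ belong to (1). Comparing eigenvalues as in \S\ref{ss:central}, we see that on $M$ the dot $x_2$ is $z_m$, and $x_m,\dots,x_4$ are $z_2,\dots,z_{m-2}$.

Apply Theorem~\ref{thm:klr} to $D''=\cH(L_1)$. The resulting $D$ is an $R^\Lambda$-module. By Proposition~\ref{prop:pure}, the quotient of $E_\bj L_1$ by $\sum_{s\in S}x_sE_\bj L_1$ lies in $\cT$. Hence $\Xi N\in\cT$. By \eqref{eq:sl2} and its symmetric form, $N$ is a summand of the image of $\Xi N$ under the adjoint of $\Xi$.
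\end{proof}

Consider the exact functor $\cF=\tr_{(r+3,m+1)}F_mF_{m-1}$, with values in $G'$-modules, and the weight
\[
\kappa=(1,0,\dots,0,-1,-2,\dots,-(a-1))
\]
of $G'$. The next statement does not depend on (D). Its proof occupies \S\S\ref{ss:separate}--\ref{ss:contract}.

\begin{prop}\label{prop:sub}
The module $\cF N$ has highest weight $\lambda=\lambda^0+p\kappa$ with $\lambda^0$ restricted, and it contains $\Sim(\lambda)$ as a submodule.
\end{prop}

\subsection{Separating the two ends}\label{ss:separate}

Put
\[
\Theta=E_2^{(1)}E_3^{(2)}\cdots E_a^{(a-1)},\qquad \Phi(K)=\Theta K/(z_3\Theta K+\dots+z_{m-2}\Theta K).
\]
The functor $\Theta$ spreads $a$ beads from runner $m-2=a+1$ over the runners $2,\dots,m-2$. The functor $\Phi$ is right exact and commutes with $\cF$. Since the $z_j$ kill highest weight vectors, the highest weight space of $\Theta K$ survives in $\Phi(K)$. We will use this without comment.

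Let $M_0=F_{m-2}^{(2)}L_2$. Its highest weight $\tau$ is obtained by moving the first two beads to runner $m-1$. Let $P=F_mF_{m-1}\nabla(\tau)$.

\begin{lem}\label{lem:separate}
We have $\cF N\cong\Phi\cF(P/z_mP)$.
\end{lem}

\begin{proof}
The tilting modules $M$ and $\Theta F_mF_{m-1}M_0$ have the same character, so they are isomorphic. The endomorphism $z_2+\dots+z_{m-2}$ of $M$ is induced by the endomorphism $z_{m-2}$ of $M_0$. Hence
\[
N\cong\Phi(P_0/z_mP_0),\qquad\text{where }P_0=F_mF_{m-1}(M_0/z_{m-2}M_0).
\]
Let $K$ be the kernel of the surjection $M_0/z_{m-2}M_0\to\nabla(\tau)$. We must show that $\cF F_mF_{m-1}K=0$.

Let $\nu$ be $\tau$ without its first bead. By \eqref{eq:terms}, the terms of $J(\nu)$ have $b=(r+2,m-1)$, $b'=(t,m-2)$ with $t\le0$, and $b'+kp=b-1$. The resulting weights are dominant. Together with $\nu$, they are exactly the highest weights of the factors of the tilting module $\tr_{(r+3,m-1)}M_0$. The eigenvalues of $z_{m-2}$ differ by $(r+2-t)p$. So Lemma~\ref{lem:coker} gives $\tr_{(r+3,m-1)}K=0$.

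Thus all composition factors of $K$ have their first bead below $(r+3,m-1)$. This property is preserved by $F_{m-1}$ and $F_m$, and the claim follows.
\end{proof}

\subsection{The upper end}

Write $\nabla_i=\nabla(\tau+\epsilon_i)$ and $\nabla_{ij}=\nabla(\tau+\epsilon_i+\epsilon_j)$. For $i,j\ge2$, let $\nabla'_{ij}$ be the induced $G'$-module obtained from $\nabla_{ij}$ by deleting the first bead. The factors of $P$ are $\nabla_{11}$, $\nabla_{13}$, $\nabla_{22}$ and $\nabla_{23}$. Their images under $\cF$ have the following factors:
\[
\begin{array}{c|c|c|c}
\cF\nabla_{11}&\cF\nabla_{13}&\cF\nabla_{22}&\cF\nabla_{23}\\\hline
\nabla'_{22},\ \nabla'_{23}&\nabla'_{23},\ \nabla'_{34}&\nabla'_{22}&\nabla'_{23}
\end{array}
\]
In particular $\cF P$ has the same highest weight as $\nabla'_{22}$.

\begin{lem}\label{lem:upper}
The module $\nabla'_{22}$ embeds in $\cF(P/z_mP)$.
\end{lem}

\begin{proof}
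Let $P'\subset P$ be the submodule with factors $\nabla_{13}$ and $\nabla_{23}$. Let $P''=F_m\nabla_2$, which is the submodule with factors $\nabla_{22}$ and $\nabla_{23}$. Then $P'\cap P''=\nabla_{23}$. Over $\cO$, the operator $z_m$ is a scalar on $P/P'$, and $z_{m+1}$ is a scalar on $P'$. So over $\bk$ we have $z_mP\subset P'$ and $z_{m+1}P'=0$. It now suffices to prove that $\cF(z_mP')=\cF\nabla_{23}$. For then the image of $\cF P''$ in $\cF(P/z_mP)$ is $\nabla'_{22}$.

On $F_{m-1}\nabla(\tau)$, the operator $z_m$ induces a map $\phi:\nabla_1\to\nabla_2$. It is nonzero, by Remark~\ref{rmk:rank1} applied to the first two beads. On $P'$ we have $z_m=z_m+z_{m+1}=F_m(z_m)$. So $z_mP'$ is the image of $\nabla_{13}\subset F_m\nabla_1$ under $F_m\phi$, and it lies in $\nabla_{23}$.

This image is nonzero. Indeed, $E_m$ kills $\nabla_1$ and $\nabla_2$, so \eqref{eq:sl2} identifies $E_mF_m\phi$ with $\phi\oplus\phi$. The submodule $E_m\nabla_{13}\cong\nabla_1$ of $\nabla_1^{\oplus2}$ is embedded by a pair of scalars, so $\phi\oplus\phi$ does not vanish on it.

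Hence $z_mP'$ contains the socle of $\nabla_{23}$. The functor $\cF$ does not kill this socle, as one sees by tensoring its highest weight vector twice with that of $V$. So the induced map $\cF\nabla_{13}\to\nabla'_{23}$ is nonzero. It vanishes on the submodule $\nabla'_{34}$ for weight reasons, and is therefore onto.
\end{proof}

\subsection{The lower end}

In this subsection and the next we work with $G'$ only. We write $V$ for its natural module, and $\epsilon_1$ for the highest weight of $V$.

For $1\le j\le a$ let $\sigma_j$ be the weight whose outer beads are
\[
(r+1,i)\ \ (2\le i\le m+1),\qquad (t,j+1)\ \ (1-j\le t\le0),\qquad(0,i)\ \ (j+2\le i\le a+1).
\]
These weights are restricted cores, and $\nabla'_{22}=\nabla(\sigma_a+p\epsilon_1)$. We put $\lambda^0=\sigma_1$ and $\kappa^-=\kappa-\epsilon_1$. We have $\Phi=\Phi_2\cdots\Phi_a$, where $\Phi_j(K)=E_j^{(j-1)}K/z_{j+1}E_j^{(j-1)}K$.

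The proof of the next lemma is a homological form of the ribbon combinatorics of \cite{lt}.

\begin{lem}\label{lem:step}
Let $2\le j\le a$ and $w=j-1$. The highest weight vector of $\Phi_j\Sim(\sigma_j)$ generates the simple module $\Sim(\sigma_w)\otimes(\bigwedge^wV^*)^{(1)}$.
\end{lem}

\begin{proof}
Let $b_1<b_2<\cdots$ be the beads of $\sigma_w$. The beads $b_1,\dots,b_w$ lie at consecutive levels of runner $j$, with $b_w=(0,j)$, and $b_{w+1}=(0,j+1)$. The highest weight $\nu$ of $E_j^{(w)}\Sim(\sigma_j)$ is obtained by lowering $b_1,\dots,b_w$ by $p$. So $\Sim(\nu)$ is the stated tensor product. Let $\alpha$ be the simple root between the beads $b_{w+1}$ and $b_w-p$ of $\nu$. By Remark~\ref{rmk:rank1}, the submodule generated by the highest weight vector does not have the weight $\nu-\alpha$.

If this submodule is not simple, it has a weight $\mu<\nu$ with $\Ext^1(\Sim(\nu),\Sim(\mu))\ne0$, and hence $\Ext^1(\Sim(\nu),\nabla(\mu))\neq0$. We show that this forces $\mu=\nu-\alpha$, which is a contradiction.

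Since $w<p$, we get $\Ext^1(\Delta(\sigma_w),\nabla(\mu)\otimes(V^{(1)})^{\otimes w})\ne0$. In the derived category, $\nabla(\mu)\otimes V^{(1)}$ is an iterated extension of the complexes $R\Ind(\mu+p\epsilon_i)$, induced from the Borel subgroup. Adding $p\epsilon_i$ raises one bead by $p$. By \cite[II.5.4]{jantzen}, the complex vanishes if the new position is occupied. Otherwise it is the induced module of the new set of beads, placed in the degree given by the number of beads passed. Consequently, $\mu$ is obtained from $\sigma_w$ by $w$ moves, each lowering a bead by $p$ to a vacant position, and exactly one bead is passed in total.

The bead $b_w$ can only move after $b_1,\dots,b_{w-1}$ have moved. That would use all $w$ moves without passing a bead, so $b_w$ stays in place. Hence the first move of $b_{w+1}$, if there is one, passes $b_w$. For $i\ge w+2$, the interval $[b_i-p,b_i)$ contains at least two of the beads $b_w,b_{w+1},\dots$. The first such $b_i$ to move would therefore be blocked, or would bring the number of passed beads to two. So these beads stay in place too, and $b_{w+1}$ must move.

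A second move of $b_{w+1}$ would require $b_1,\dots,b_{w-1}$ to have moved, which makes $w+1$ moves. So the other $w-1$ moves are made by $b_1,\dots,b_{w-1}$. Since $\mu\le\nu$, the bead $b_1$ moves at most once, and then so does each of the others. Thus each moves exactly once, and $\mu=\nu-\alpha$.
\end{proof}

\begin{cor}\label{cor:lower}
The highest weight vector of $\Phi\Sim(\sigma_a)$ generates a submodule isomorphic to $\Sim(\lambda^0)\otimes\nabla(\kappa^-)^{(1)}$.
\end{cor}

\begin{proof}
The $\Phi_j$ commute with tensoring by Frobenius twists. So Lemma~\ref{lem:step} gives a map
\[
\Sim(\lambda^0)\otimes\Bigl(\bigotimes_{w=1}^{a-1}{\textstyle\bigwedge^w}V^*\Bigr)^{(1)}\to\Phi\Sim(\sigma_a)
\]
which is nonzero on the highest weight vector. The tensor product in brackets has highest weight $\kappa^-$. It is a polynomial representation of $\mathrm{GL}(V^*)$ of degree $\binom a2<p$, and all such representations are semisimple. In particular $\nabla(\kappa^-)$ is a simple summand of it.
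\end{proof}

\subsection{Joining the two ends}\label{ss:contract}

\begin{lem}\label{lem:contract}
The module $\Phi\nabla(\sigma_a+p\epsilon_1)$ contains $\Sim(\lambda^0)\otimes\nabla(\kappa)^{(1)}$.
\end{lem}

\begin{proof}
Put $U=\Theta\nabla(\sigma_a)$ and $U^+=\Theta\nabla(\sigma_a+p\epsilon_1)$. We write $\tr$ for the truncation of a module at its largest first coordinate. All factors of the good filtration of $U^+$ have the same first bead. By Kempf's vanishing theorem, $U^+$ is therefore induced from the module $\tr U^+$ of the corresponding maximal parabolic subgroup. Since truncation commutes with $\Theta$, we have $\tr U^+\cong\tr(\Sym^pV\otimes U)$. Frobenius reciprocity gives a map
\[
\pi:\Sym^pV\otimes U\to U^+,
\]
which intertwines $1\otimes z_j$ with $z_j$ and is nonzero on the highest weight vector. It kills every vector all of whose $G'$-translates project to zero in $\tr(\Sym^pV\otimes U)$.

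After a twist by a power of the determinant, we may assume that $\sigma_a$ has first coordinate $0$. Then $U$ is a polynomial representation of $\mathrm{GL}(V^*)$, so the monoid $\End(V^*)$ acts on it and on its subquotients. Let $\theta$ be the first vector of the standard basis of $V^*$. For $\varphi\in V^*$, let $g_\varphi$ be the endomorphism which sends $\theta$ to $\varphi$ and fixes the other basis vectors. We view $\Sym^pV\otimes U$ as the space of homogeneous polynomial maps $f:V^*\to U$ of degree $p$. The projection to the truncation is then $f\mapsto g_0f(\theta)$.

For a weight vector $y\in U$ with first coordinate $-p$, define $f_y(\varphi)=g_\varphi y$. For $g\in G'$, the projection of $gf_y$ is $g_0\,g\,g_{g^{-1}\theta}\,y$. The endomorphism $g_0\,g\,g_{g^{-1}\theta}$ kills $\theta$, so it is unchanged by right multiplication with $g_0$. As $g_0y=0$, we conclude that $\pi(f_y)=0$. It follows that the induced map
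\[
\bar\pi:\Sym^pV\otimes\Phi\nabla(\sigma_a)\to\Phi\nabla(\sigma_a+p\epsilon_1)
\]
kills $f_y$ for every weight vector $y\in\Phi\nabla(\sigma_a)$ with first coordinate $-p$.

By Corollary~\ref{cor:lower} we can restrict $\bar\pi$ to $\Sim(\lambda^0)\otimes(V\otimes\nabla(\kappa^-))^{(1)}$. The kernel of the restriction is $\Sim(\lambda^0)\otimes K^{(1)}$, for a submodule $K\subset V\otimes\nabla(\kappa^-)$ which does not have the weight $\kappa$. Take $y=v^0\otimes y'$, where $v^0\in\Sim(\lambda^0)$ is a highest weight vector and $y'\in\nabla(\kappa^-)$ has first coordinate $-1$. Since $g_\varphi v^0=v^0$, we find that $K$ contains the linear map $f_{y'}:\varphi\mapsto g_\varphi y'$.

Let $K_0$ be the kernel of the surjection $V\otimes\nabla(\kappa^-)\to\nabla(\kappa)$. The argument of the third paragraph, with $1$ in place of $p$, shows that $f_{y'}\in\tr K_0$. The map $y'\mapsto f_{y'}$ is injective, since $f_{y'}(\theta)=y'$. By the Pieri and branching rules its source has the same dimension as $\tr K_0$. So $\tr K_0\subset K$. The module $K_0$ is polynomial in $V^*$ of degree $<p$, hence semisimple, and all its highest weights have first coordinate $0$. So $\tr K_0$ generates $K_0$, and $K_0\subset K$. Finally $K/K_0$ is a submodule of $\nabla(\kappa)$ without the weight $\kappa$, so it is zero.
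\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sub}]
By Lemmas~\ref{lem:separate} and~\ref{lem:upper}, the module $\cF N$ has the same highest weight $\lambda=\lambda^0+p\kappa$ as $\Phi\nabla'_{22}$. They also give a map $\Phi\nabla'_{22}\to\cF N$ which is nonzero in that weight. By Lemma~\ref{lem:contract}, the highest weight vector of the source generates $\Sim(\lambda)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We have $m\le7(p-n)$. So for $c$ small enough, the hypothesis of the theorem implies \eqref{eq:size}.

Assume that (D) holds. By Proposition~\ref{prop:inT}, the $G$-module $N^+=F_mF_{m-1}N$ lies in $\cT$. Let $\tilde\lambda^0$ be the restricted weight of $G$ obtained from $\lambda^0$ by adding a bead at $(r+2,m+1)$. Then $\tilde\lambda=\tilde\lambda^0+p(1,\kappa)$ is obtained from $\lambda$ by adding a bead at $(r+3,m+1)$. Let $H$ be the dual of the functor $H_X$ for $X=Q(\tilde\lambda^0)$. It is exact and covariant, sends $\Sim(\tilde\lambda^0+p\mu)$ to $\Sim(\mu)$, and kills all other simple modules.

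The module $H(N^+)$ is tilting, and its weights have first coordinate at most $1$. By Proposition~\ref{prop:sub}, $\tr_1H(N^+)$ is a tilting $G'$-module with highest weight $\kappa$. Let $N'\subset N^+$ be the $G$-submodule generated by $\Sim(\lambda)\subset\cF N$. Its truncation is $\Sim(\lambda)$. So $\Sim(\tilde\lambda)$ occurs once in $N'$, and it is the only composition factor with first bead $(r+3,m+1)$. Therefore
\[
\Sim(\kappa)\cong\tr_1H(N')\subset\tr_1H(N^+).
\]
In a tilting module, a nonzero vector of highest weight generates a Weyl module. Hence the Weyl module $\Delta(\kappa)$ of $G'=\mathrm{GL}_{n-1}$ is simple.

However, the first and last beads of $\kappa$ differ by $a+n-2=p+1$. So \eqref{eq:sum} gives $J(\kappa)=\chi(\kappa-\alpha_0)$, where $\alpha_0$ is the highest root of $G'$. This is nonzero because $\kappa-\alpha_0$ is dominant. This contradiction shows that (D) fails.

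It remains to see that, for $\mathrm{SL}_n$ and $p>h$, the formula \eqref{eq:rw} implies (D). In \cite[\S\S5.4--5.6]{rw}, the bound $p\ge2h-2$ is used only to replace a tilting module by a projective $G_1T$-module. For any $p>h$, the computation made there identifies the right-hand side of \eqref{eq:rw}, up to a translation, with the baby Verma multiplicities of $\Til(2(p-1)\rho+w_0\mu)$. Here $\mu$ is a weight in the restricted alcove which is a translate of $A$. The left-hand side gives in the same way the multiplicities of the injective hull of $\Sim(\mu)$ over $G_1T$, which is a summand of this tilting module. So \eqref{eq:rw} implies (D) for one weight in each restricted alcove. By translation, (D) then holds for all restricted weights, see \cite[\S2.4]{bnps1}. \qed

\begin{thebibliography}{BNPS5}

\bibitem[AR]{ar} P.~Achar and S.~Riche, \emph{Tilting modules for reductive algebraic groups: characters and support varieties}, arXiv:2511.05063.

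\bibitem[BNPS1]{bnps0} C.~Bendel, D.~Nakano, C.~Pillen and P.~Sobaje, \emph{Counterexamples to the tilting and $(p,r)$-filtration conjectures}, J. Reine Angew. Math. \textbf{767} (2020).

\bibitem[BNPS2]{bnps1} \bysame, \emph{On Donkin's tilting module conjecture I: lowering the prime}, arXiv:2103.14164.

\bibitem[BNPS3]{bnps2} \bysame, \emph{On Donkin's tilting module conjecture II: counterexamples}, arXiv:2107.11615.

\bibitem[BNPS4]{bnps3} \bysame, \emph{On Donkin's tilting module conjecture III: new generic lower bounds}, arXiv:2209.04675.

\bibitem[BNPS5]{bnps4} \bysame, \emph{On Donkin's tilting module conjecture IV: new frontiers}, arXiv:2609.13483.

\bibitem[BK]{bk} J.~Brundan and A.~Kleshchev, \emph{Blocks of cyclotomic Hecke algebras and Khovanov--Lauda algebras}, Invent. Math. \textbf{178} (2009).

\bibitem[CR]{cr} J.~Chuang and R.~Rouquier, \emph{Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification}, Ann. of Math. \textbf{167} (2008).

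\bibitem[Do]{donkin} S.~Donkin, \emph{On tilting modules for algebraic groups}, Math. Z. \textbf{212} (1993).

\bibitem[Fu]{fulton} W.~Fulton, \emph{Flags, Schubert polynomials, degeneracy loci, and determinantal formulas}, Duke Math. J. \textbf{65} (1992).

\bibitem[Ja]{jantzen} J.~C.~Jantzen, \emph{Representations of algebraic groups}, second edition, Amer. Math. Soc., 2003.

\bibitem[KK]{kk} S.-J.~Kang and M.~Kashiwara, \emph{Categorification of highest weight modules via Khovanov--Lauda--Rouquier algebras}, Invent. Math. \textbf{190} (2012).

\bibitem[KL]{kl} M.~Khovanov and A.~Lauda, \emph{A categorification of quantum $\mathfrak{sl}(n)$}, Quantum Topol. \textbf{1} (2010).

\bibitem[LV]{lv} A.~Lauda and M.~Vazirani, \emph{Crystals from categorified quantum groups}, Adv. Math. \textbf{228} (2011).

\bibitem[LT]{lt} B.~Leclerc and J.-Y.~Thibon, \emph{Littlewood--Richardson coefficients and Kazhdan--Lusztig polynomials}, Adv. Stud. Pure Math. \textbf{28} (2000).

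\bibitem[RW1]{rw} S.~Riche and G.~Williamson, \emph{A simple character formula}, arXiv:1904.08085.

\bibitem[RW2]{rw-smith} \bysame, \emph{Smith--Treumann theory and the linkage principle}, arXiv:2003.08522.

\bibitem[Ro]{rouquier} R.~Rouquier, \emph{Quiver Hecke algebras and 2-Lie algebras}, Algebra Colloq. \textbf{19} (2012).

\bibitem[So]{sobaje} P.~Sobaje, \emph{On character formulas for simple and tilting modules}, arXiv:1902.10308.

\bibitem[Wi]{williamson} G.~Williamson, \emph{Schubert calculus and torsion explosion}, J. Amer. Math. Soc. \textbf{30} (2017).

\end{thebibliography}

\end{document}
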